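\documentclass[12pt,a4paper]{article}
\usepackage{amssymb, amsmath, amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\begin{document}
\begin{center}
{\textsf{\large On Truncation and Slabs for the XY Model}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{abstract}
Consider the ferromagnetic XY model on $\Z^d$, $d\geq 2$, with arbitrary translation invariant couplings, summable or not, at any temperature below the onset of spontaneous magnetization. We show that a bounded part of the interaction dominates, on a coarser lattice, the nearest neighbour Villain model at an arbitrarily low temperature. For $d=2$, where truncation destroys the magnetization, the truncated model is therefore in a Kosterlitz--Thouless phase with an arbitrarily small decay exponent. For $d\geq3$ the same holds in thick slabs, which is a Grimmett--Marstrand theorem for the XY model, and the truncated model on $\Z^d$ stays magnetized.
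\end{abstract}

\vspace{0.3cm}

Let $d\geq2$, and let $J=(J_a)_{a\in\Z^d}$ be nonnegative couplings with $J_a=J_{-a}$ and $J_0=0$, whose support generates $\Z^d$. Each site carries an angle $\theta_x\in\T=\mathbf R/2\pi\Z$. We write $\sigma_x=e^{i\theta_x}$ and $\sigma_x\cdot\sigma_y=\cos(\theta_x-\theta_y)$. The XY model in a finite set $\Lambda$, with free boundary condition, has density proportional to
$$\exp\Big(\beta\sum_{\{x,y\}\subset\Lambda}J_{x-y}\,\sigma_x\cdot\sigma_y\Big).$$
The truncated couplings are $J^N_a=J_a\mathbf 1_{|a|\leq N}$, and $\la\cdot\ra_{N,\Lambda}$ is the corresponding expectation. For infinite $\Lambda$ we take the monotone limit over finite subsets. If $J$ is summable, let $m^*(\beta)$ be the infinite volume limit of $\la\cos\theta_0\ra$ with boundary condition $\theta\equiv0$, and let $\beta_c(J)=\inf\{\beta:m^*(\beta)>0\}$. If $J$ is not summable, put $\beta_c(J)=0$.

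Suppose that $\beta>\beta_c(J)$. Has some truncated model already gone through a phase transition at the same $\beta$? Friedli, de Lima and Sidoravicius \cite{FLS} record the belief that in two or more dimensions a transition never depends on the tail of the interaction, and confirm it for percolation along the axes of $\Z^2$ when $\limsup p_n>0$. The percolation problem goes back to \cite{MS,SSV}. After many partial results, among them \cite{Be,FL,Ba}, its non-summable case was settled in \cite{HST}, and the Potts model reduces to that case \cite{FL}.

For a continuous symmetry the belief looks doubtful in the plane. There long range couplings can produce a magnetization \cite{KP}, while every truncation has at least power law decay of correlations \cite{McS}. The most that can survive is a Kosterlitz--Thouless phase. The known constructions of that phase need a low temperature \cite{FS} or a planar graph \cite{EL,AHPS}, and a truncated model just beyond $\beta_c(J)$ offers neither. The same obstacle affects slabs. The slab theorem of Grimmett and Marstrand \cite{GM}, on which \cite{FLS} rests, was extended to the Ising model in \cite{Bo}. To our knowledge it had no counterpart for the XY model, even with nearest neighbour couplings on $\Z^3$.

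\begin{theo}\label{T1} $(d\geq2)$ Let $\beta>\beta_c(J)$.

{\rm(i)} For every $\eta>0$ there are $N$ and $c>0$ such that, in the slab $S_N=\Z^2\times\{-N,\dots,N\}^{d-2}$, which is the whole plane if $d=2$,
\begin{equation}\label{main}
\la\sigma_0\cdot\sigma_x\ra_{N,S_N}\geq c\,|x|^{-\eta}\qquad\text{for all }x\in\Z^2\times\{0\}^{d-2},\ x\neq0.
\end{equation}

{\rm(ii)} If $d\geq3$, then $\beta_c(J^N)<\beta$ for large $N$. Hence $\beta_c(J^N)\downarrow\beta_c(J)$.
\end{theo}

For non-summable couplings, including the lacunary ones of \cite{FLS}, this applies to every $\beta>0$. Part (i) comes from a renormalization inequality. Put
$$v_\tau(\phi)=\sum_{j\in\Z}e^{-\tau j^2/2}e^{ij\phi}>0,$$
and let $\la\cdot\ra^{\rm V}_{\tau,U}$ be the Villain model on $U\subset\Z^d$, with weight $v_\tau(\phi_u-\phi_{u'})$ on each nearest neighbour edge of $U$. The parameter $\tau$ is its temperature.

\begin{theo}\label{T2} $(d\geq2)$ Let $\beta>\beta_c(J)$ and $\tau>0$. There are $N$, $c>0$, independent vectors $z_1,\dots,z_d\in\Z^d$ (along the axes if $d\geq3$), and sites $x_u$ within distance $N$ of $z(u)=\sum_iu_iz_i$, $u\in\Z^d$, such that
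$$\la\sigma_{x_u}\cdot\sigma_{x_{u'}}\ra_{N,\Lambda(U)}\geq c\,\la\cos(\phi_u-\phi_{u'})\ra^{\rm V}_{\tau,U}$$
for all finite $U\subset\Z^d$ and $u,u'\in U$. Here $\Lambda(U)$ is the set of sites within distance $N$ of $z(U)$.
\end{theo}

The idea is that a large ordered block, seen from finitely many distant sites, is close to a star with a rigid centre. Averaging over suitable phase shifts turns it into an exact star, and such shifts can only decrease correlations \cite{MMP}. Garban and Spencer \cite{GS} used the inequality of \cite{MMP} with quenched phases, and Dario and Garban \cite{DG} coarse-grained the diluted XY model by Wells' inequality. Both arguments need a low temperature. Here the phases are annealed and found by deconvolution, which allows any $\beta>\beta_c(J)$.

Let $\varepsilon_J(\xi)=\sum_aJ_a(1-\cos\xi\cdot a)$, and let $I(J)$ be the mean of $1/\varepsilon_J$ over $\T^d$. We use two classical theorems.
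\begin{itemize}
\item (Mermin--Wagner; see \cite{BPK}.) If $J$ is summable and $I(J)=\infty$, then $m^*\equiv0$.
\item (Fr\"ohlich--Spencer \cite{FS}.) For every $\eta>0$ there are $\tau,c>0$ such that $\la\cos(\phi_u-\phi_{u'})\ra^{\rm V}_{\tau,\Z^2}\geq c(1+|u-u'|)^{-\eta}$.
\end{itemize}

\step{Step 1. Correlation inequalities.}
A {\it network} is a finite multigraph on a vertex set $V$ in which each edge $xy$ has a weight $w(\theta_x-\theta_y)$, where $w=e^{K\cos}$ with $K\geq0$, or $w=v_\tau$. The angles have density proportional to the product of the weights. A constant boundary condition counts as one more vertex. For $p\in\Z^V$ put $G(p)=\la\cos p\cdot\theta\ra$ and $\psi(p)=-\log G(p)$.

The next lemma follows from Ginibre's duplication \cite{Gi}. The Villain case of (a) is in \cite{RS}. Part (d), and the use we shall make of (c), come from \cite{MMP}.

\begin{lem}\label{L1} Let $p,q,s\in\Z^V$.

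{\rm(a)} $G(p)\geq0$ and $G(p+q)G(p-q)\geq G(p)^2G(q)^2$. Consequently
$$\psi(p+q)\leq2\psi(p)+2\psi(q),\qquad \psi(jp)\leq j^2\psi(p)\quad(j\in\Z).$$

{\rm(b)} $|G(s+p+q)G(s)-G(s+p)G(s+q)|^2\leq2\,{\rm Cov}(\cos p\cdot\theta,\cos q\cdot\theta)$.

{\rm(c)} If $G'$ is obtained by decreasing some of the constants $K$, then
$$|G(p+q)G'(q)-G(q)G'(p+q)|^2\leq2\big(G(p)-G'(p)\big).$$
In particular $G$ is increasing in the couplings.

{\rm(d)} If each weight is replaced by $w(\theta_x-\theta_y+A_{xy})$, with arbitrary real $A_{xy}$, the new measure satisfies $|\la e^{ip\cdot\theta}\ra_A|\leq G(p)$.
\end{lem}

\noindent{\bf Proof.} For real $a,b$, the function $w(a-b)w(a+b)$ is a sum of terms $f(a)f(b)$ with $f$ real. For $v_\tau$, write both factors as sums of Gaussians and split according to the parity of the sum of the two indices. For the other weights, and more generally for $K\geq K'\geq0$, expand
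$$e^{K\cos(a-b)+K'\cos(a+b)}=e^{(K+K')\cos a\cos b+(K-K')\sin a\sin b}.$$
If $a,b$ are independent and uniform on $\T^V$, so are $\theta=a-b$ and $\theta'=a+b$. The joint density of the two systems is thus a positive semidefinite kernel in $(a,b)$. Testing it on the functions $e^{ip\cdot a}$ shows that
$$\mathcal M(p,q)=G\Big(\frac{p+q}2\Big)G'\Big(\frac{p-q}2\Big)$$
is a positive semidefinite matrix on each class of $\Z^V$ modulo $2$. Its diagonal entries are $G(p)\leq 1$.

Now apply the Cauchy--Schwarz inequality for $\mathcal M$. For (a), take $G'=G$ and the vectors $\delta_{p+q}$ and $\delta_{p-q}$. For (b), take $G'=G$ and the vectors $\delta_{p+q}-\delta_{p-q}$ and $\delta_{2s+p+q}$. For (c), take $\delta_p-\delta_{-p}$ and $\delta_{p+2q}$. The bound on $\psi(jp)$ holds because $\psi(jp)-j^2\psi(p)$ is concave in $j$ and vanishes at $0$ and $1$.

For (d), let $\theta'$ be the shifted system. The joint density is still a sum of terms $f(a)f(b)$, since on each edge both arguments are shifted by $A_{xy}/2$. For every real $\alpha$,
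$$\cos p\cdot\theta-\cos(p\cdot\theta'+\alpha)=2\sin(p\cdot a+\alpha/2)\sin(p\cdot b+\alpha/2),$$
so the left side has nonnegative expectation. \qed

\step{Step 2. Replacing a piece of a network.}
A {\it piece} is a network with a set of distinguished vertices, its {\it terminals}. Let $W$ be the density of the terminal angles. We say that the piece {\it yields} $W'$ if $W'=W*\kappa$ for some probability measure $\kappa$.

\begin{lem}\label{L2} Suppose that a network is an edge-disjoint union of pieces, which may share vertices, and that the $j$-th piece yields $W'_j$. Then
$$G(p)\geq\Big|\int e^{ip\cdot\theta}\prod_jW'_j\,d\theta\Big|\Big/\int\prod_jW'_j\,d\theta .$$
\end{lem}

\noindent{\bf Proof.} In the weight of the $j$-th piece, replace $\theta$ by $\theta+A^j$. By Lemma \ref{L1}(d), the modulus of the integral of $e^{ip\cdot\theta}$ against the shifted weight is at most $G(p)$ times the shifted partition function. Average this inequality over independent $A^j$, with $-A^j$ distributed as $\kappa_j$ on the terminals and uniformly elsewhere. The $j$-th weight becomes a multiple of $W'_j$. \qed

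\medskip
The {\it $\tau$-star} on terminals $1,\dots,k$ is the function $\frac1{2\pi}\int\prod_iv_\tau(\theta_i-\phi)\,d\phi$, and $\phi$ is its {\it centre}. Densities are taken relative to normalized Haar measure. We write $e_i$ for the coordinate vectors, and call $p$ {\it neutral} if its coordinates sum to zero. By rotation invariance, $G(p)=0$ unless $p$ is neutral.

\begin{lem}\label{L3}
{\rm(a)} A piece with two terminals and $\psi(e_1-e_2)\leq C_0$ yields $v_\tau(\theta_1-\theta_2)$ for $\tau=2C_0+4$. It does so for any prescribed $\tau>0$ if $C_0$ is small enough.

{\rm(b)} For every $C_0$ there is $\tau$ such that, for every $k\geq3$, the following holds with some $\delta>0$. Suppose that a network has vertices $0,1,\dots,k$ with
$$\psi(e_i-e_j)\leq C_0,\qquad{\rm Cov}(\sigma_i\cdot\sigma_{i'},\sigma_j\cdot\sigma_{j'})\leq\delta$$
for all distinct $i,i',j,j'$. Then, with terminals $1,\dots,k$, it yields the $\tau$-star.
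\end{lem}

It is essential that $\tau$ does not depend on $k$.

\medskip
\noindent{\bf Proof.} (a) The required $\kappa$ has Fourier coefficients $e^{-\tau j^2/2+\psi(j(e_1-e_2))}$. These lie between $e^{-\tau j^2/2}$ and $e^{-(\tau/2-C_0)j^2}$. If $\tau=2C_0+4$, the Fourier series is at least $1-2\sum_{j\geq1}e^{-2j^2}>0$. If $\tau$ is fixed and $C_0\to0$, it tends uniformly to $v_\tau>0$.

(b) Put $C_1=18C_0+19$ and $\tau=2C_1+4$. Fix $k$, and take a sequence of such networks whose covariances tend to $0$. It suffices to show that, along a subsequence, they yield the $\tau$-star. Writing a neutral $p\in\Z^{\{0,\dots,k\}}$ as $\sum_ip_i(e_i-e_0)$, Lemma \ref{L1}(a) gives
\begin{equation}\label{crude}
0\leq\psi_n(p)\leq2^kC_0|p|^2 .
\end{equation}
We may therefore assume that $\psi_n$ converges pointwise to some $\psi$ on neutral vectors.

{\it The limit factorizes.} Let $s$ have coordinate sum $-1$, and let $i\geq1$. By Lemma \ref{L1}(b), the difference $\psi(s+e_i)-\psi(s+e_0)$ is unchanged when $e_j-e_l$ is added to $s$, for $j,l\notin\{0,i\}$. For $s_0=0$ it is thus a function $a_i(s_i)$, and
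$$\psi(s+e_i)-\psi(s+e_j)=a_i(s_i)-a_j(s_j).$$
From now on $p$ is neutral with $p_0=0$. Define $f_i$ by $f_i(0)=0$ and $f_i(t+1)-f_i(t)=a_i(t)$. Then $\psi(p)=\sum_if_i(p_i)$, since the difference of the two sides vanishes at $0$ and is invariant under adding $e_i-e_j$. As $\psi$ is even, we may replace each $f_i$ by its even part. For distinct $i,j,l$ we then have
$$2f_i(t)=\psi(t(e_i-e_j))+\psi(t(e_i-e_l))-\psi(t(e_j-e_l))\leq2C_0t^2 .$$

{\it A uniform bound.} Fix a large $B=B(k)$. For large $n$ we have $\psi_n(p)\leq(C_0+1)|p|^2$ whenever $|p|\leq B$. If $|p|>B$, put $t=\lceil2|p|/B\rceil\leq3|p|/B$. Round the coordinates of $p/t$ up or down to obtain a neutral integer vector $p'$. Then $|p'|\leq B$ and $|p-tp'|\leq t\sqrt k$. By Lemma \ref{L1}(a) and \eqref{crude},
$$\psi_n(p)\leq2t^2(C_0+1)B^2+2^{k+1}C_0kt^2\leq C_1|p|^2 .$$

{\it Deconvolution.} The required $\kappa_n$ has Fourier coefficients $e^{-\tau|p|^2/2+\psi_n(p)}$ for neutral $p$, and $0$ otherwise. They are bounded by $e^{-2|p|^2}$. Hence $\kappa_n$ converges uniformly to
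$$\frac1{2\pi}\int\prod_i\Big(\sum_{j\in\Z}e^{-\tau j^2/2+f_i(j)}e^{ij(\theta_i-\phi)}\Big)d\phi .$$
Each factor is at least $1-2\sum_{j\geq1}e^{-2j^2}>0$. So $\kappa_n>0$ for large $n$. \qed

\step{Step 3. An infrared estimate.}
To produce ordered blocks we need a substitute for the infrared bound of \cite{FSS}, since reflection positivity is not available. A {\it flow} is an antisymmetric function $F_{xy}$ on the edges, and ${\rm div}F(x)=\sum_yF_{xy}$.

\begin{lem}\label{L4} Consider a finite XY model with couplings $K_{xy}\geq0$. Fix a vertex $o$ and put $m_x=\la\sigma_x\cdot\sigma_o\ra$. For every flow $F$ supported on edges with $K_{xy}m_xm_y>0$,
$$\Big\la\Big|\sum_x{\rm div}F(x)\frac{\sigma_x}{m_x}\Big|^2\Big\ra\leq4\sum_{\{x,y\}}\frac{F_{xy}^2}{K_{xy}m_x^2m_y^2}.$$
\end{lem}

\noindent{\bf Proof.} Take two independent copies $\sigma,\sigma'$ and an antisymmetric real function $t_{xy}$. Put
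$$X=\sum_{\{x,y\}}K_{xy}t_{xy}\big(\sigma_x\overline{\sigma'_y}-\sigma_y\overline{\sigma'_x}\big).$$
Write $\theta=a-b$, $\theta'=a+b$ and $\alpha_{xy}=\arctan t_{xy}$. The sum of ${\rm Im}X$ and the two Boltzmann exponents equals
\begin{align*}
2\sum_{\{x,y\}}K_{xy}\sqrt{1+t_{xy}^2}\,\big[&\cos b_x\cos b_y\cos(a_x-a_y-\alpha_{xy})\\
&+\sin b_x\sin b_y\cos(a_x-a_y+\alpha_{xy})\big].
\end{align*}
Expand its exponential in monomials in $\cos b_x$, $\sin b_x$ and $e^{\pm ia_x}$. Every such monomial has a nonnegative integral, and the $\alpha_{xy}$ only contribute phases. The integral therefore does not decrease if we delete them. What remains is the squared partition function with couplings $K\sqrt{1+t^2}\leq K+Kt^2/2$. Hence $\la e^{{\rm Im}X}\ra\leq\exp\sum Kt^2$.

The law of $X$ is rotation invariant. Scaling $t$ to zero therefore gives $\la|X|^2\ra=2\la({\rm Im}X)^2\ra\leq4\sum Kt^2$. The conditional expectation of $X\sigma'_o$ given $\sigma$ is $\sum K_{xy}t_{xy}(m_y\sigma_x-m_x\sigma_y)$. Choose $t_{xy}=F_{xy}/(K_{xy}m_xm_y)$ and apply Jensen's inequality. \qed

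\step{Step 4. Reduction to summable couplings.}
We first show that $\beta_c(J)\leq16\,I(J)$ for summable $J$. Let $\beta>16\,I(J)$. Identify the complement of a finite box to one vertex $o$, and let $\underline m=\min_xm_x$. The unit current from $x$ to $o$ has energy at most $I(J)/\beta$, so Lemma \ref{L4} gives
$$m_x^{-2}-1\leq4I(J)/(\beta\underline m^4).$$
At a minimizing site this gives $\underline m^2(1-\underline m^2)<1/4$, so $\underline m^2\neq1/2$. Since $\underline m$ is continuous in $\beta$ and tends to $1$, we have $\underline m^2>1/2$ for all $\beta>16\,I(J)$, as claimed.

Now let $J$ be non-summable. Replacing it by $\min(J,1)$, assume $J\leq1$. Given $\lambda>0$, choose disjoint finite symmetric sets $P_0,P_1,\dots$ with $M_j=\sum_{a\in P_j}J_a\geq4^{j+1}+\lambda$. Put
$$J'=\sum_j\lambda2^{-j}M_j^{-1}J\mathbf 1_{P_j}\leq J .$$
By the Parseval and Chebyshev inequalities, $\sum_{P_j}J_a\cos\xi\cdot a\leq M_j/2$ outside a set of normalized measure at most $4/M_j\leq4^{-j}$. Off that set $\varepsilon_{J'}\geq\lambda2^{-j-1}$. Hence $I(J')\leq10/\lambda$. Restoring the values of $J$ on a finite generating set, we obtain summable couplings below $J$ with arbitrarily small $\beta_c$.

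By monotonicity it suffices to prove the theorems for these. From now on $J$ is summable and $\beta_c(J)<\beta$, so that $I(J)<\infty$. Constants $c,C$ may depend on $J$, $d$ and $\beta$.

\step{Step 5. The shape of the blocks.}
Let $\tilde J_a=\mathbf 1_{|a|=1}$ if $d\geq3$, and $\tilde J_a=J_a+\mathbf 1_{|a|=1}$ if $d=2$. For a finite set $A$, write $\E_A(g)=\sum_{\{x,y\}\subset A}\tilde J_{x-y}(g_x-g_y)^2$.

\begin{lem}\label{L5} There are sets $A_n\subset\Z^d$ and a function $\delta(s)\to0$ such that, for all $g$ and all $T,T'\subset A_n$ with $|T|,|T'|\geq s$,
\begin{equation}\label{poinc}
\Big(\frac1{|T||T'|}\sum_{x\in T}\sum_{y\in T'}|g_x-g_y|\Big)^2\leq\delta(s)\,\E_{A_n}(g).
\end{equation}
For $d\geq3$ they are the cubes $\{-n,\dots,n\}^d$. For $d=2$ they consist of the lattice points of centred ellipses whose minimal radius of curvature tends to infinity.
\end{lem}

In the plane we avoid corners, since long edges may be unusable there.

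\medskip
\noindent{\bf Proof.} It suffices to find $b^*$, independent of $n$ and with $\sum_jb^*(2^j)<\infty$, such that for $A=A_n$ and $s\leq|A|$,
\begin{equation}\label{FK}
\sum_xg_x^2\leq s\,b^*(s)\,\E_A(g)\qquad\text{whenever }|{\rm supp}\,g|\leq\min(s,|A|/2).
\end{equation}
Indeed, subtract a median from $g$, and let $h_1\geq h_2\geq\cdots$ be the values of its positive or negative part $h$. Apply \eqref{FK} to the slices of $h$ between the heights $h_{2^{j+1}}$ and $h_{2^j}$. The energies of the slices sum to at most $\E_A(g)$. By Cauchy--Schwarz, $h_{2^j}^2\leq2\E_A(g)\sum_{i>j}b^*(2^i)$. The mean of $h$ over $T$ is at most the mean of $h_1,\dots,h_s$, and \eqref{poinc} follows.

For $d\geq3$, \eqref{FK} is the usual Faber--Krahn inequality in a cube, with $b^*(s)=Cs^{2/d-1}$. Let $d=2$.

{\it Choice of a scale.} Let $\varepsilon_N=\varepsilon_{\tilde J^N}$, so that $\varepsilon_N(\xi)\geq c|\xi|^2$ on $[-\pi,\pi]^2$. Let $\varphi_N(t)$ be $t$ times the mean of $e^{-t\varepsilon_N}$ over $\T^2$; we allow $N=\infty$. Using $\varepsilon_N(2\xi)\leq4\varepsilon_N(\xi)$ on $[-\pi/2,\pi/2]^2$, we get $\varphi_N(4t)\leq\varphi_N(t)+4te^{-ct}$. Therefore
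\begin{equation}\label{mono}
\varphi_N(t')\leq C\varphi_N(t)+C/t\qquad(t'\geq t\geq1).
\end{equation}
We claim that there is a nonincreasing function $b(t)\geq1/t$, with $\sum_jb(2^j)<\infty$, such that for infinitely many $N$
\begin{equation}\label{select}
\varphi_N(t')\leq b(t)\qquad\text{whenever }1\leq t\leq N^{1/2}\text{ and }t'\geq t.
\end{equation}
By \eqref{mono}, it is enough to treat $t'=t$. Let $r(u)=\sum_{|a|>u}\tilde J_a$.

Suppose first that $r(N)\leq1/N$ infinitely often. For such $N$ and $t\leq N$ we have $\varphi_N(t)\leq e^2\varphi_\infty(t)$. Also $\sum_j\varphi_\infty(2^j)<\infty$, because $I(J)<\infty$. Together with \eqref{mono} this gives the claim.

Otherwise $r(u)>1/u$ for all integers $u\geq u_0$, with some $u_0\geq16$. Then infinitely many $N$ satisfy
\begin{equation}\label{mass}
r(u)-r(N)\geq u^{-3/2}\qquad\text{for all integers }u\in[u_0,N^{1/2}].
\end{equation}
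To see this, suppose that \eqref{mass} fails for all $N>N_1$. Start from an $N>N_1$ with $r(N)<1/(2N_1)$, and repeatedly pass to a value $u$ violating \eqref{mass}. We end at some $u\in[u_0,N_1]$ with $r(u)\leq r(N)+2u^{-3/2}\leq1/u$, a contradiction.

Take $N$ as in \eqref{mass} and $u_0^2\leq t\leq N^{1/2}$. The vectors with $\sqrt t<|a|\leq N$ have total mass $\omega\geq ct^{-3/4}$. Jensen's inequality over these vectors gives
$$\varphi_N(t)\leq t\sup_{|a|>\sqrt t}\int_{\mathbf R^2}e^{-ct|\xi|^2-t\omega(1-\cos\xi\cdot a)}d\xi\leq C(t\omega)^{-1/2}\leq Ct^{-1/8}.$$
Here we used that the period of the cosine is at most $2\pi/\sqrt t$. This proves \eqref{select}.

For a large $N$ satisfying \eqref{select}, put
$$\Sigma=\sum_a\tilde J^N_a\,aa^{\sf T},\qquad\rho=\sqrt{\det\Sigma},\qquad\|x\|^2=x^{\sf T}\Sigma^{-1}x .$$
The eigenvalues of $\Sigma$ lie in $[c,CN^2]$. Since $\varepsilon_N(\xi)\leq\xi^{\sf T}\Sigma\xi/2$, letting $t'\to\infty$ in \eqref{select} gives $1/\rho\leq Cb(N^{1/2})$. Define
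$$\Omega=\{\|x\|\leq N^{40}\},\qquad A=\Omega\cap\Z^2 .$$
The radius of curvature of $\partial\Omega$ is at least $cN^{39}$, and $|A|\leq CN^{82}$. We prove \eqref{FK} with $b^*(s)=Cb(t_0)$, where $t_0=s^{1/200}\leq N^{1/2}$.

{\it Small sets, $s\leq N^{11}$.} Let $Z$ be the continuous time walk with rates $\tilde J^N$. Let $Y$ be the walk from $x\in A$ that follows the jumps of $Z$ but suppresses those leaving $A$. Take $t=C's\,b(t_0)$ with $C'$ a large constant. Then $t_0\leq t\leq CN^{11}$, and \eqref{select} gives $\sup_yP(Z_t=y)\leq1/(C's)$. We exhibit an event $H$, of probability at least $c$ independent of $C'$, on which no jump is suppressed during $[t+1,2t+1]$. We always include in $H$ that there are at most $N^{12}$ jumps up to time $2t+1$, which has probability tending to $1$. If ${\rm dist}(x,\partial\Omega)>N^{13}$, nothing more is needed.

Otherwise, let $u$ be the signed Euclidean distance to the tangent line at the nearest boundary point, with linear part $u'$. Then $\Omega\subset\{u\geq0\}$. Within the range of the walk, $\Omega$ contains $\{u\geq CN^{-13}\}$. So a suppressed jump $a$ has $u'(a)\leq CN^{-13}$, and all suppressions together lower $u(Y)$ by at most $C/N$. Choose a unit lattice vector $e$ with $u'(e)\geq2^{-1/2}$, and choose $q\geq0$ with
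$$P(u'(Z_t)\geq q)\geq1/8\geq P(u'(Z_t)>q).$$
Require that the only jump in $[0,1]$ is $e$, that $u'(Z)$ increases by at least $q$ over $[1,t+1]$, and that during $[t+1,2t+1]$ it stays at least $u'(Z_{t+1})-q$. These events are independent, and the last has probability at least $3/4$ by L\'evy's inequality. On $H$ we have $u(Y)\geq1/2$ throughout the last interval, so no jump is suppressed there.

It follows that $P(Y_{2t+1}\notin S)\geq c-1/C'\geq c/2$ for every $x\in A$ and every set $S$ with $|S|\leq s$. The lowest Dirichlet eigenvalue of $Y$ on $S$ is thus at least $c/t$. This gives \eqref{FK}.

{\it Large sets, $s>N^{11}$.} Extend $g$ to be constant on unit squares, and let $\bar g$ be its convolution with a smooth bump of radius $N^2$. Write $\E=\E_A(g)$ and $\Omega'=\{\|x\|\leq N^{40}-N^3\}$. On the $N$-neighbourhood of $\Omega'$, the nearest neighbour part of $\E$ gives
$$\int|g-\bar g|^2\leq CN^4\E,\qquad\int|\nabla^2\bar g|^2\leq CN^{-4}\E .$$
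Convolution contracts $L^2$ norms, so $\sum_a\tilde J^N_a\int_{\Omega'}|\bar g(x+a)-\bar g(x)|^2dx\leq2\E$. Taylor's formula then gives
$$\int_{\Omega'}\nabla\bar g^{\sf T}\Sigma\nabla\bar g\leq C\E .$$
Cover $\Omega'$, with bounded overlap, by convex sets $\Omega'\cap\{\|x-y\|\leq\ell\}$ with $y\in\Omega'$ and $\ell^2=C's/\rho$. For $C'$ large, each of them has area at least $2s$ or equals $\Omega'$. In both cases $g$ vanishes on at least a third of it. The Poincar\'e inequality for convex sets now yields $\int_{\Omega'}g^2\leq C(s/\rho+N^4)\E$.

Finally, each site in the remaining boundary layer is joined to a unit square inside $\Omega'$ by $N^5$ steps in $A$ along one coordinate direction. Therefore $\sum_Ag^2\leq C(s/\rho+N^{10})\E\leq Cs\,b(t_0)\E$. \qed

\step{Step 6. Blocks are ordered.}
The pressure is convex, so we can fix $\beta_1\in(\beta_c(J),\beta)$ at which it is differentiable. Let $M=m^*(\beta_1)>0$. Let $\la\cdot\ra^0$ and $\la\cdot\ra^+$ be the infinite volume states at $\beta_1$ with free and with constant boundary condition. We recall from \cite{MMP} that
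\begin{equation}\label{free}
\la\sigma_x\cdot\sigma_y\ra^0=\la\sigma_x\cdot\sigma_y\ra^+\qquad\text{for all }x,y.
\end{equation}
Indeed, by differentiability the two states have the same energy. By monotonicity, \eqref{free} then holds whenever $J_{x-y}>0$. Lemma \ref{L1}(c) propagates the equality along paths. By Lemma \ref{L1}(a), both sides of \eqref{free} are at least $M^4$.

Let $B_r$ be the lattice ball of radius $r$ about $0$, and let $\bar\sigma_T=|T|^{-1}\sum_{x\in T}\sigma_x$.

\begin{lem}\label{L6} There are an integer $R$ and $\mu>0$ such that the XY model on $D_n=A_n+B_R$, with couplings $\beta_1J$ and free boundary condition, has the following properties.

{\rm(a)} For large $n$, $\la\sigma_x\cdot\sigma_y\ra\geq\mu$ for all $x,y\in A_n$. If $d\geq3$, this remains true with $J^{2R}$ in place of $J$.

{\rm(b)} If $T_n,T'_n\subset A_n$ have sizes tending to infinity, then ${\rm Var}(\bar\sigma_{T_n}\cdot\bar\sigma_{T'_n})\to0$.
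\end{lem}

\noindent{\bf Proof.} (a) Put $\gamma=M^4/2$ and $\mu=\gamma^6/8$. Fix $r_0$ such that each unit lattice vector is joined to $0$ by a path of $J$-edges in $B_{r_0}$. Below we choose $s\geq r_0$ depending only on $J$ and $\beta_1$. For large $n$, each of the sets $T_x=A_n\cap(x+B_s)$, $x\in A_n$, has at least $s$ points. By \eqref{free} we can choose $R$ so that in the free model on $B_R$ all pairs in $B_s$ have correlation at least $\gamma$. By monotonicity, all pairs in $x+B_s$ then have correlation at least $\gamma$ in $D_n$, for every $x\in A_n$.

Multiply the couplings by $t\geq1$, which preserves these bounds. Fix $o\in A_n$, put $m_x=\la\sigma_x\cdot\sigma_o\ra$, and let $\bar m_T$ be the mean of $m$ over $T$. We show that
\begin{equation}\label{gap}
\min_{A_n}m\geq\mu\quad\text{implies}\quad\min_{A_n}m\geq2\mu .
\end{equation}
Assume the left side. By Lemma \ref{L1}(a), $m\geq\gamma^2\mu^2$ on $A'=A_n+B_{r_0}$. For $T,T'\subset A_n$ put
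$$f=m\Big(\frac{\mathbf 1_T}{|T|\bar m_T}-\frac{\mathbf 1_{T'}}{|T'|\bar m_{T'}}\Big).$$
For every $g$,
$$\sum_xf_xg_x=\frac1{|T||T'|\bar m_T\bar m_{T'}}\sum_{x\in T}\sum_{y\in T'}m_xm_y(g_x-g_y).$$
The Dirichlet form of the couplings on $A'$ is at least $c\,\E_{A_n}$. By \eqref{poinc} and Thomson's principle, there is a flow in $A'$ with divergence $f$ and energy at most $C\mu^{-4}\delta(s')$, provided $|T|,|T'|\geq s'$. Lemma \ref{L4} gives
\begin{equation}\label{align}
\Big\la\Big|\frac{\bar\sigma_T}{\bar m_T}-\frac{\bar\sigma_{T'}}{\bar m_{T'}}\Big|^2\Big\ra\leq C_2\,\delta(s'),
\end{equation}
where $C_2$ depends only on $J$ and $\beta_1$. Choose $s$ with $C_2\delta(s)\leq1$, and take $T=T_x$, $T'=T_o$. We have $\bar m_{T_o}\geq\gamma$ and $\la|\bar\sigma_{T_x}|^2\ra\geq\gamma\geq\gamma^2$. The triangle inequality in $L^2$ gives
$$\gamma/\bar m_{T_x}\leq1+1/\gamma\leq2/\gamma .$$
Hence some $y\in T_x$ has $m_y\geq\gamma^2/2$, and Lemma \ref{L1}(a) gives $m_x\geq\gamma^2m_y^2\geq2\mu$. This is \eqref{gap}.

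By \eqref{poinc}, the set $A_n$ is connected in $D_n$. So $\min_{A_n}m$ is continuous in $t$ and tends to $1$ as $t\to\infty$. By \eqref{gap} it is at least $2\mu$ at $t=1$. For $d\geq3$, only edges of length at most $2R$ were used.

(b) By (a), the estimate \eqref{align} holds at $t=1$. It shows that, up to an error that is small in $L^2$ when $\ell$ and $n$ are large, $\bar\sigma_{T_n}$ and $\bar\sigma_{T'_n}$ are deterministic bounded multiples of $\bar\sigma_{B_\ell}$. It remains to show that
$$\lim_{\ell\to\infty}\limsup_{n\to\infty}{\rm Var}\,|\bar\sigma_{B_\ell}|^2=0 .$$
By \eqref{free} and Jensen's inequality,
$$\lim_n\la|\bar\sigma_{B_\ell}|^2\ra=\la|\bar\sigma_{B_\ell}|^2\ra^+\geq M^2 .$$
For the fourth moment, take four distant sites $x_1,\dots,x_4$. Fixing at $0$ all angles outside the balls $x_i+B_r$ can only increase $\la\cos(\theta_{x_1}-\theta_{x_2}+\theta_{x_3}-\theta_{x_4})\ra$. Since $J$ is summable, the balls decouple as the sites separate. Letting then $r\to\infty$, the resulting bound tends to $M^4$. Hence $\la|\bar\sigma_{B_\ell}|^4\ra\leq M^4+o(1)$ as $\ell\to\infty$, uniformly in $n$. \qed

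\step{Proof of Theorem \ref{T2}.}
Let $f_i$ be unit vectors along the axes of the cube or ellipse defining $A_n$, and let $\ell_i$ be its half-widths. Let $z_i$ be a lattice point nearest to $(2\ell_i+2R+5)f_i$. The blocks $D_n+z(u)$, $u\in\Z^d$, are disjoint. Give each of them the couplings $\beta_1J$.

The boundary is nearly flat around $\ell_if_i$, on a scale tending to infinity. Near this point we can therefore find pairs $y\in A_n$, $y'\in A_n+z_i$ with $|y-y'|\leq2R+20$, which are far from one another and whose number tends to infinity with $n$. Join each pair by a self-avoiding path of $J$-edges, taken from a fixed finite list up to translation, and give this path the couplings $(\beta-\beta_1)J$. Call these paths, and their translates by the vectors $z(u)$, {\it connectors}. They can be taken mutually disjoint. Thus blocks and connectors together use no more than the couplings $\beta J$.

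By Lemma \ref{L3}(a), each connector yields $v_{\tau_2}$ between its ends, with $\tau_2$ independent of $n$. Let $\tau_1$ be given by Lemma \ref{L3}(b) for $C_0=\log(1/\mu)$. As $k\to\infty$, the probability measure proportional to $v_{2\tau_1+\tau_2}^{\,k}$ concentrates at $0$. By Lemma \ref{L3}(a), we can fix $k$ such that $k$ parallel edges of weight $v_{2\tau_1+\tau_2}$ yield $v_\tau$.

For each nearest neighbour edge $uu'$ of $\Z^d$, choose $k$ of the connectors between the corresponding blocks, uniformly at random. In each $A_n+z(u)$ choose two further uniform sites, $x_u$ and a spare one. Make these choices periodic under $2\Z^d$, and otherwise independent. Each block then contains $2dk+2$ independent marked sites, each uniform on a set whose size tends to infinity. In particular they are distinct with high probability.

For four marked sites of one block, ${\rm Cov}(\sigma_i\cdot\sigma_{i'},\sigma_j\cdot\sigma_{j'})$ is nonnegative by Lemma \ref{L1}(b). Its mean over the choices is a covariance of two variables of the form $\bar\sigma_T\cdot\bar\sigma_{T'}$, which tends to $0$ by Lemma \ref{L6}(b). There are only $2^d$ types of blocks. So, for large $n$, some choice makes the hypotheses of Lemma \ref{L3}(b) hold in every block, with the spare site as vertex $0$. Fix such an $n$ and such a choice. Take $N$ larger than the diameter of a block together with its connectors.

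In the model on $\Lambda(U)$, keep only the blocks indexed by $U$ and the chosen connectors between them. By Lemma \ref{L2}, the correlation $\la\sigma_{x_u}\cdot\sigma_{x_{u'}}\ra$ does not increase when each block is replaced by a $\tau_1$-star, with centre $\phi_u$, and each connector by an edge of weight $v_{\tau_2}$. Now integrate out the terminals. Adjacent centres become joined by $k$ parallel edges of weight $v_{2\tau_1+\tau_2}$. For $u\neq u'$, the correlation becomes $e^{-\tau_1}\la\cos(\phi_u-\phi_{u'})\ra$. A second application of Lemma \ref{L2}, to this network of centres, replaces each bundle of parallel edges by one edge of weight $v_\tau$. The theorem follows with $c=e^{-\tau_1}$. \qed

\step{Proof of Theorem \ref{T1}.}
(i) Choose $\tau$ by the Fr\"ohlich--Spencer theorem for the exponent $\eta/2$. Apply Theorem \ref{T2} with $U$ increasing to $\Z^2\times\{0\}^{d-2}$. This gives
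$$\la\sigma_{x_u}\cdot\sigma_{x_{u'}}\ra_{N,S_N}\geq c(1+|u-u'|)^{-\eta/2}.$$
After increasing $N$, every site of $\Z^2\times\{0\}^{d-2}$ is joined to some such $x_u$ by a path of $J^N$-edges of bounded length in $S_N$. Its correlation with $x_u$ is therefore bounded below. Lemma \ref{L1}(a) now gives \eqref{main}.

(ii) By Lemma \ref{L6}(a), the free infinite volume state with couplings $\beta_1J^{2R}$ has all its two-point correlations at least $\mu$. Fixing the angles outside two distant balls, as in the proof of Lemma \ref{L6}(b), shows that the spontaneous magnetization for these couplings is at least $\sqrt\mu$. Hence $\beta_c(J^N)\leq\beta_1<\beta$ for $N\geq2R$. For summable $J$, the inequality $\beta_c(J^N)\geq\beta_c(J)$ follows from monotonicity, and otherwise it is trivial. \qed

\medskip
\noindent{\bf Remark.} For the nearest neighbour model in $d\geq3$, the threshold in Theorem \ref{T1}(i) is exact. If $\beta<\beta_c$, the infrared bound \cite{FSS} shows that the sum of $\la\sigma_x\cdot\sigma_y\ra$ over pairs in an axis segment of length $n$ is $O(n\log n)$. So \eqref{main} fails in every slab when $\eta<1$. Thus, for any fixed $\eta\in(0,1)$, the inverse temperatures at which \eqref{main} sets in converge to $\beta_c$ as the thickness grows.

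\smallskip
\noindent{\bf Remark.} For summable planar couplings with $I(J)=\infty$ we have $\beta_c(J)=\infty$, and the theorems say nothing. We do not know whether the Kosterlitz--Thouless point of such a model is always the limit of those of its truncations. For spins with three or more components no analogue of \eqref{main} should be expected, in view of the exponential decay proved in \cite{DHY} for the planar Heisenberg model.

\end{document}
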